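\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf The approach to jamming for random sequential packing of randomly oriented solids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pack copies of a convex solid sequentially in $\R^d$, $d\ge2$, with uniformly random positions and orientations. It has been conjectured that the density approaches its jamming limit like $t^{-1/m}$, where $m$ is the number of degrees of freedom of the solid. We prove the upper bound $t^{-1/m+o(1)}$ for every convex solid. We establish the law $At^{-1/3}$ predicted by Talbot, Tarjus and Schaaf for all non-circular ellipses, the laws $At^{-1/5}$ and $At^{-1/6}$ for ellipsoids close to a ball in $\R^3$, and the exponent $1/3$ for all rectangles. In full generality the conjecture is false: every exponent in $[2/5,1/2)$ occurs for a smooth planar convex solid with $m=3$. The proofs rest on a form of stabilization that holds for all sizes of the solid at once.
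\end{abstract}

\section{Main results}

Let $d\ge2$ and let $S\subset\R^d$ be a {\em solid}, that is, a compact convex set with interior points. Choose as its {\em centre} an interior point fixed by all rotational symmetries of $S$ (the centroid will do), and put the centre at the origin. A {\em placement} is an image of $S$ under an orientation-preserving rigid motion. The placements form the manifold
$$
M:=\R^d\times (SO(d)/\Gamma),\qquad \Gamma:=\{R\in SO(d):RS=S\},
$$
whose dimension $m$ is the number of {\em degrees of freedom} of $S$. Thus $m=3$ for every planar solid other than a disc. We give $M$ the product of Lebesgue measure and the rotation invariant probability measure.

Let placements arrive according to a Poisson process of unit intensity on $M\times[0,\infty)$. An arrival is {\em accepted} if it is disjoint from all placements accepted before it. Write $\rho(t)$ for the mean number of centres per unit volume accepted by time $t$. This increases to the {\em jamming limit} $\rho(\infty)$. Our subject is the {\em deficit}
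$$
u(t):=\rho(\infty)-\rho(t).
$$

The process is a standard model for the irreversible adsorption of proteins and colloidal particles, which are seldom spherical; see the surveys \cite{Ev,TTVV}. Jamming limits are commonly estimated by extrapolating finite-time data, and this requires knowing how $u$ decays.

For intervals on the line, R\'enyi's solution \cite{Re} gives a deficit of order $1/t$. Feder \cite{Fe} observed the order $t^{-1/2}$ for discs, and Pomeau \cite{Po} and Swendsen \cite{Sw} argued for $t^{-1/d}$ for balls. Swendsen expected the same exponent for other randomly oriented shapes. However, Talbot, Tarjus and Schaaf \cite{TTS} found $t^{-1/3}$ for ellipses, by simulation and a heuristic count of small holes. The same exponent was then reported for squares \cite{VT} and rectangles \cite{VTRT}. These findings support the conjecture that
\begin{equation}\label{conj}
u(t)\ \mbox{ is of order }\ t^{-1/m}
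\end{equation}
whatever the shape; see \cite{HFJ,Ev,TTVV,Ba}.

Rigorous work in dimension $d\ge2$ has had other aims. Penrose \cite{Pe} proved that the jamming limit exists. Central limit theorems are due to Penrose and Yukich \cite{PY} at finite times and to Schreiber, Penrose and Yukich \cite{SPY} at saturation. These papers give no rate for $u$, and we know of no earlier proof of a rate for a solid with $m>d$. The heuristic arguments assume that the widths of small holes have a bounded density. This is the main difficulty, because the walls of a hole may themselves have been fitted into small holes.

Here we show that one half of (\ref{conj}) always holds at the level of exponents, that the predictions for ellipses and rectangles are correct, and that the other half fails in general.

\begin{theo}\label{T1}
{\rm (i)} For every solid, $u(t)\le t^{-1/m+o(1)}$ as $t\to\infty$.

{\rm (ii)} If $S$ is semialgebraic and has $C^1$ boundary, then the limit
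$A(S):=\lim_{t\to\infty}t^{1/m}u(t)$ exists and is finite.
\end{theo}

\begin{theo}\label{T2}
{\rm (i)} For every ellipse other than a disc,
$$
u(t)\sim A(S)\,t^{-1/3},\qquad 0<A(S)<\infty .
$$

{\rm (ii)} There is $\alpha_0>1$ with the following property. Let $S\subset\R^3$ be an ellipsoid whose longest and shortest axes have ratio in $(1,\alpha_0)$. Then $u(t)\sim A(S)t^{-1/m}$ with $0<A(S)<\infty$, where $m=5$ if two axes are equal and $m=6$ otherwise.

{\rm (iii)} For every rectangle, including the square, there is $c>0$ such that
$ct^{-1/3}\le u(t)\le t^{-1/3+o(1)}$ as $t\to\infty$.
\end{theo}

\begin{theo}\label{T3}
For each $\nu\in[2/5,1/2)$ there is a planar solid with $m=3$, whose boundary is $C^2$ with positive curvature, such that for some $c>0$,
$$
ct^{-\nu}\le u(t)\le t^{-\nu+o(1)}\qquad\mbox{as } t\to\infty .
$$
\end{theo}

{\bf Remarks.}

1. {\em Stabilization.} Our starting point is the key idea of \cite{SPY}. With high probability a cell is saturated by a fixed time, whatever happens outside a neighbourhood of it. The exceptional cells do not percolate, and the early history is controlled by the causal chains of \cite{PY}. In \cite{SPY} the saturation time comes from a compactness argument. Lemma \ref{sat} gives it a polynomial tail.

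2. {\em Varying the size.} We pack the solids $\la S$, for all $\la\in[1,2]$, using the same arrivals. Stabilization shows that only $t^{o(1)}$ different packings appear near the origin by time $t$. Each of them has a hole only for a set of sizes $\la$ of length at most $t^{-1/m+o(1)}$. Since a change of size amounts to a change of time scale, this replaces the assumption on the widths of holes.

3. {\em Lower bounds.} These come from deterministic configurations that we call traps. The picture of a hole bounded by $m+1$ contacts underlies \cite{TTS}, and is familiar from the theory of frictionless grips \cite{MSS}. We must also show that no competing placement can destroy the hole.

4. {\em Dependence on shape.} Baule \cite{Ba} found shape-dependent exponents in the solvable model where all centres lie on a line. There an angle subject to a quadratic constraint counts as half a degree of freedom. The case $\nu=2/5$ of Theorem \ref{T3} realizes this mechanism in the plane.

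5. {\em What is not proved.} For ellipsoids in $\R^3$ far from a ball, we show that $A(S)$ exists but not that it is positive. For rectangles we do not remove the $o(1)$.

6. {\em Conventions.} Positive constants $c,C$ may change from line to line. By the scaling relation (\ref{scale}) we may assume that $S$ lies in the ball of radius $1/6$ about its centre. We do so except when describing examples.

\section{Notation, auxiliary results}

For $z=(x,R\Gamma)\in M$ put $S_\la(z):=x+\la RS$. Following Perram and Wertheim \cite{PW}, define the {\em contact function}
$$
g(z,z'):=\min\{\la\ge0:S_\la(z)\cap S_\la(z')\ne\emptyset\}.
$$
The two solids of size $\la$ are disjoint if and only if $g>\la$, and have disjoint interiors if and only if $g\ge\la$. A set $X\subset M$ is a {\em $\la$-packing} if $g(y,y')>\la$ for all distinct $y,y'\in X$. Put
$$
f_X(z):=\min\{3,\ \inf_{y\in X}g(z,y)\}.
$$
We use three elementary properties.
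\begin{itemize}
\item We have $g(z,z')\ge3|x-x'|$. So $f_X(z)$ depends only on those elements of $X$ whose centres are at distance less than $1$ from $x$.
\item If $az$ denotes $z$ with its centre multiplied by $a>0$, then $g(az,az')=a\,g(z,z')$.
\item Give $M$ an invariant Riemannian metric. Since $S$ contains a ball about its centre, $S_\la(z')\subset S_{\la+C_S\,{\rm dist}(z,z')}(z)$ for $\la\le3$ and some constant $C_S$. So $f_X(z)$ is $C_S$-Lipschitz in $z$ and in each element of $X$.
\end{itemize}

Let $Q_r$ be the set of placements with centre in $[-r,r]^d$, and let $D:=Q_{1/2}$. Let $K_r$ be the largest cardinality of a $1$-packing in $Q_r$, and put $K:=K_4$. We write $|\cdot|$ for the measure on $M$ and on its powers. Define
$$
\phi(X):=\max_{Q_3}f_X,\qquad H_\la(X):=\{z\in Q_2:f_X(z)>\la\}.
$$

For $0<\la\le2$, let $X_\la(t)$ be the set of arrivals accepted by time $t$ when each arrival $z$ is given the solid $S_\la(z)$. A placement $z$ is {\em available} at size $\la$ and time $t$ if $f_{X_\la(t)}(z)>\la$. Let $Y_\la(t)$ be the number of arrivals in $D$ accepted at size $\la$ after time $t$. Dilating space by $1/\la$ gives
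\begin{equation}\label{scale}
\E Y_\la(t)=\la^{-d}u(\la^dt).
\end{equation}

\begin{defn}
The solid satisfies {\em condition $V(\kappa)$} if there is $c>0$ such that for all $\la\in[1,2]$, all $\la$-packings $X$ and all $\eps>0$,
$$
\max_Df_X\ge\la+\eps\quad\Longrightarrow\quad|H_\la(X)|\ge c\eps^\kappa .
$$
\end{defn}
By the Lipschitz property, {\em every solid satisfies $V(m)$}.

A {\em chain} is a sequence of one or more arrivals with increasing times, in which consecutive centres are at distance at most $1$. Let $N_r(t)$ count the arrivals from which some chain leads to $Q_r\times[0,t]$. The next lemma is the argument of \cite{PY}. It also shows that the packings $X_\la$ are almost surely well defined for all $\la\le2$ simultaneously.

\begin{lemm}\label{chain}
For $p,t\ge1$ we have $\|N_r(t)\|_p\le C_{p,r}\,t^{d+1}$. The interval $[1,2]$ can be divided into at most $1+N_r(t)^2$ intervals, on each of which $\la\mapsto X_\la(t)\cap Q_r$ is constant.
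\end{lemm}

{\em Proof.} The mean number of chains of $k$ arrivals ending in $Q_r\times[0,t]$ is at most $C_r(Ct)^k/k!$. So the length $\ell$ of the longest one satisfies $P[\ell\ge k]\le C_re^{-k}$ for $k\ge C't$. All arrivals counted by $N_r(t)$ lie in $Q_{r+\ell}\times[0,t]$, and the moment bound follows by the Cauchy--Schwarz inequality. The decisions on these arrivals depend on $\la$ only through the comparisons of $\la$ with their mutual contact values. \qed

We call a probability {\em negligible} if it is $O(t^{-q})$ for every $q$.

\begin{lemm}\label{void}
Outside an event of negligible probability, $|H_\la(X_\la(t))|\le t^{-1}\log^2t$ for all $\la\in[1,2]$.
\end{lemm}

{\em Proof.} The set in question is $H_\la(X)$ for a set $X$ of at most $K$ arrivals in $Q_4\times[0,t]$. It contains no arrival up to time $t$, since every such arrival is accepted or meets an accepted one. For fixed $X$ the sets $H_\la(X)$ are nested. So the chance that one of them has measure above $t^{-1}\log^2t$ and receives no arrival by time $t$ is at most $e^{-\log^2t}$. The multivariate Mecke formula \cite[Theorem 4.4]{LP} bounds the total probability by $Ct^Ke^{-\log^2t}$. \qed

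For Theorem \ref{T1}(ii) we need a result of Comte, Lion and Rolin \cite{CLR}: the $k$-dimensional volume of a bounded semialgebraic family of sets of dimension at most $k$ is a polynomial in globally subanalytic functions of the parameter and their logarithms. For a single parameter $\eps\downarrow0$, Puiseux expansion then shows that such a volume $v(\eps)$ either vanishes for all small $\eps$ or satisfies
\begin{equation}\label{clr}
v(\eps)\sim c\,\eps^a|\log\eps|^b
\end{equation}
with $c>0$, $a$ rational and $b$ a non-negative integer. If $S$ is semialgebraic, then so is the lift of $g$ to $(\R^d\times SO(d))^2$. Haar measure on $SO(d)$ is a multiple of Hausdorff measure, so (\ref{clr}) applies to the sets defined below in terms of $g$.

\section{Stabilization for all sizes at once}

Let $J(t)$ be the least number of intervals into which $[1,2]$ can be divided so that $\la\mapsto X_\la(t)\cap Q_4$ is constant on each. In this section we show that $J(t)$ grows more slowly than any power of $t$.

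The first lemma says that there is always a moment at which all holes near the origin are narrow, while the surrounding solids avoid any prescribed set of small measure. As with local strong saturation in \cite{SPY}, the event that ensures this involves only nearby arrivals.

\begin{lemm}\label{window}
Fix $C_0>0$ and $\alpha\in(0,1]$. For $0<\eps<1/2$ let $Z_\eps$ be a collection of non-empty subsets of $Q_4$. Suppose that for $1\le k\le K$ its $k$-element members form a measurable subset of $Q_4^k$ of measure at most $C_0\eps^\alpha$.

There are $\gamma>0$ and $T_0$, depending only on $S,C_0,\alpha$, with the following property. For $T\ge T_0$ there is an event of probability at least $1-T^{-\gamma}$, determined by the arrivals in $Q_4\times[0,T]$, on which for every $\la\in[1,2]$ there exist $s\le T$ and $\eps\in[1/T,1/2)$ such that $X:=X_\la(s)\cap Q_4$ satisfies
$$
\phi(X)\le\la+\eps\qquad\mbox{and}\qquad X\notin Z_\eps .
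$$
\end{lemm}

{\em Proof.} Put $a:=(K+1)/\alpha$ and $b:=am+1$. Define $s_0<\dots<s_{K+1}=T$ by $s_{j+1}=s_j^b$. For $j\le K$ put $\eps_j:=s_j^{-a}$, which lies in $[1/T,1/2)$ when $T$ is large. Our event is that for each $j=0,\dots,K$:
\begin{enumerate}
\item[(a)] no set of at most $K$ arrivals in $Q_4\times[0,s_j]$ belongs to $Z_{\eps_j}$;
\item[(b)] every point of $Q_3$ is within distance $\eps_j/C_S$ of an arrival in $Q_3\times(s_j,s_{j+1}]$.
\end{enumerate}
By the Mecke formula, (a) fails with probability at most $Cs_j^K\eps_j^\alpha=C/s_j$. By covering $Q_3$ with small balls, we see that (b) fails with probability at most $C\eps_j^{-m}\exp(-cs_{j+1}\eps_j^m)=Cs_j^{am}e^{-cs_j}$. So any $\gamma<b^{-K-1}$ will do.

Assume (a) and (b), and fix $\la$. If $\phi(X_\la(s_j))>\la+\eps_j$, then by (b) some arrival in $Q_3\times(s_j,s_{j+1}]$ was available at time $s_j$. Either it is accepted, or it meets a solid accepted after time $s_j$. In both cases $X_\la\cap Q_4$ grows during $(s_j,s_{j+1}]$. This cannot happen for all $K+1$ values of $j$. Choose a $j$ for which it does not, and take $s=s_j$, $\eps=\eps_j$. \qed

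The set $X$ in this lemma is non-empty, since $\phi(\emptyset)=3$.

\begin{lemm}\label{sat}
There is $\gamma>0$ such that for all large $T$ and every interval $I\subset[1,2]$ of length at most $1/T$, the following holds. There is an event of probability at least $1-T^{-\gamma}$, determined by the arrivals in $Q_4\times[0,T]$, on which no placement in $D$ is available at time $T$ at any size $\la\in I$.
\end{lemm}

{\em Proof.} Let $\la_0:=\inf I$. Let $Z_\eps$ consist of the finite sets $X\subset Q_4$ with
$$
\max_Df_X>\la_0\qquad\mbox{and}\qquad\phi(X)\le\la_0+2\eps .
$$
Suppose that $X\in Z_\eps$ and $1+2\eps\le a\le2$. Take $z\in D$ with $f_X(z)>\la_0$. Then $az\in Q_3$ and $f_{aX}(az)>\la_0+2\eps$, so $aX\notin Z_\eps$. Hence the dilates of $Z_\eps$ by the factors $(1+2\eps)^j\in[1,2]$ are disjoint. There are at least $c/\eps$ of them. Their $k$-element parts lie in $Q_8^k$, and each has at least the measure of the $k$-element part of $Z_\eps$. That measure is therefore at most $C\eps$, uniformly in $\la_0$.

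Apply Lemma \ref{window}. For $\la\in I$ it gives $X\notin Z_\eps$ with $\phi(X)\le\la+\eps\le\la_0+2\eps$. Thus $\max_Df_X\le\la_0\le\la$. \qed

\begin{prop}\label{pieces}
For every solid, $\E[J(t)^2]\le t^{o(1)}$ as $t\to\infty$.
\end{prop}

{\em Proof.} Fix $\beta\in(0,1)$, and put $T:=t^\beta$ and $q:=8d+8$. Divide $[1,2]$ into $\lceil T\rceil$ intervals $I$ of length at most $1/T$.

{\em Percolation.} Given $I$, call $i\in\Z^d$ {\em good} if the event of Lemma \ref{sat}, translated by $i$, occurs. Otherwise call it {\em bad}. Sites at mutual $\ell^\infty$-distance at least $9$ behave independently. Call sites at $\ell^\infty$-distance $1$ adjacent. Take the sites with $\|i\|_\infty\le4$, together with all sites joined to these by paths of bad sites, and let $W_I$ be the union of the corresponding cells $i+D$. Then $Q_4\subset W_I$, and every other cell adjacent to $W_I$ is good.

If $W_I\not\subset Q_{9n}$, there is a bad site of each of the norms $9,18,\dots,9n$. This has probability at most $C_nT^{-\gamma n}$. We can therefore fix $n$, depending on $\beta$ but not on $t$, so that with probability $1-O(t^{-q})$ all the sets $W_I$ lie in $Q_{9n}$. Put $r:=9n+1$.

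{\em The history up to time $T$.} By Lemma \ref{chain} and Markov's inequality, $N_r(T)\le T^{d+2}$ outside an event of negligible probability. In that case each $I$ splits into at most $1+T^{2d+4}$ intervals on which $X_\la(T)\cap Q_r$ is constant.

{\em Records.} List the arrivals in $Q_r$ in order of time as $z_1,z_2,\dots$. They are independent and uniform. Outside an event of negligible probability, at most $t^2$ of them arrive by time $t$.

Fix a union of cells $W\subset Q_r$, an integer $0\le k\le t^2$, and at most $K_r$ indices not exceeding $k$. Let $X$ be the set of arrivals with these indices. Consider the values of $f_X$ at the first $\lfloor t^2\rfloor$ arrivals in $W$ with index above $k$. Given $z_1,\dots,z_k$, these values are independent and identically distributed. Breaking ties at random, we see that the number $L$ of strict upper records among them is dominated by a sum of independent Bernoulli variables with means $1/j$, $j\le t^2$. Hence
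$$
P[L\ge\log^2t]\le2^{-\log^2t}\prod_{j\le t^2}(1+1/j)\le(t^2+1)\,2^{-\log^2t}.
$$
The number of choices of $W$, $k$ and the indices is polynomial in $t$. So outside an event of negligible probability, $L<\log^2t$ for all of them.

{\em The history after time $T$.} Assume all these bounds. For $\la\in I$, nothing is accepted after time $T$ in the good cells surrounding $W_I$. A later arrival $z\in W_I$ is therefore accepted exactly when $f_X(z)>\la$, where $X$ consists of $X_\la(T)\cap Q_r$ and the arrivals accepted in $W_I$ since time $T$.

Take a subinterval of $I$ on which $X_\la(T)\cap Q_r$ and the first $j\ge0$ subsequent acceptances in $W_I$ do not depend on $\la$. They form a fixed set $X$. The next acceptance is the first later arrival in $W_I$ with $f_X>\la$. It is a strict record, and it moves along the list of records as $\la$ increases. So the subinterval splits into at most $1+\log^2t$ intervals, on each of which the next acceptance by time $t$ is either fixed or absent. There are at most $K_r$ acceptances. Therefore, for large $t$,
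$$
J(t)\le\lceil T\rceil\,(1+T^{2d+4})\,(1+\log^2t)^{K_r}\le t^{(2d+6)\beta}
$$
with probability $1-O(t^{-q})$.

By Lemma \ref{chain}, $\|J(t)\|_4\le Ct^{2d+2}$. By the Cauchy--Schwarz inequality and the choice of $q$, the exceptional event contributes $O(1)$ to $\E[J(t)^2]$. Since $\beta$ was arbitrary, the proof is complete. \qed

\section{Isolated holes, deficit asymptotics}

\begin{prop}\label{upper}
If $S$ satisfies $V(\kappa)$, then $u(t)\le t^{-1/\kappa+o(1)}$.
\end{prop}

{\em Proof.} Take one of the $J(t)$ intervals, and let $X$ be the value of $X_\la(t)\cap Q_4$ on it. If $Y_\la(t)>0$, then $\la<\max_Df_X$. On the event of Lemma \ref{void}, condition $V(\kappa)$ forces $\max_Df_X-\la\le C(t^{-1}\log^2t)^{1/\kappa}$. Also $Y_\la(t)\le K$ always. So outside an event of negligible probability,
\begin{equation}\label{pathwise}
\int_1^2Y_\la(t)\,d\la\le CJ(t)\,(t^{-1}\log^2t)^{1/\kappa}.
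\end{equation}
By (\ref{scale}) the left side has mean at least $2^{-d}u(2^dt)$. Now use Proposition \ref{pieces}. \qed

To remove the $o(1)$, we show that late holes do not interact. The geometric reason is that two places for a smooth solid, with disjoint interiors, almost never close at the same size.

\begin{lemm}\label{null}
Suppose $S$ has $C^1$ boundary, and let $k\ge1$. For almost every $X\in M^k$ there are no $\la\in[1,2]$ and $z,z'\in Q_2$ such that
$$
f_X(z)=f_X(z')=\phi(X)=\la\qquad\mbox{and}\qquad g(z,z')\ge\la .
$$
\end{lemm}

{\em Proof.} The function $\phi$ is Lipschitz on $M^k$, so it is differentiable almost everywhere. Suppose that it is differentiable at $X$ and that such $\la,z,z'$ exist. For $a$ near $1$ we have $\phi(aX)\ge f_{aX}(az)=a\phi(X)$. So the derivative of $\phi$ with respect to the centre of some $y\in X$ is non-zero. Let $\ell$ be the derivative of $\phi$ with respect to $y$, regarded as a linear form on infinitesimal rigid motions.

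Say that an infinitesimal motion {\em releases} $z$ if, for all small positive times, its flow makes $S_\la(y)$ disjoint from $S_\la(z)$. Such a motion of $y$ keeps $f_X(z)\ge\la$, so $\ell$ is non-negative on it. The same holds for $z'$. We shall show that $\ell\ge0$ on every translation. Then $\ell$ vanishes on translations, a contradiction.

If $S_\la(y)$ is disjoint from $S_\la(z)$ or from $S_\la(z')$, this is immediate. Otherwise it touches them in compact convex sets $F$ and $F'$. Let $n$ and $n'$ be the outer unit normals of $S_\la(z)$ and $S_\la(z')$ on these sets. A motion whose velocity has positive $n$-component throughout $F$ releases $z$. Indeed, the points of $S_\la(y)$ near $F$ move strictly off the separating hyperplane, and the others are at a positive distance from $S_\la(z)$. The corresponding statement holds for $z'$.

If $n\ne n'$, every vector is a sum $v+v'$ with $v\cdot n>0$ and $v'\cdot n'>0$, and we are done.

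If $n=n'$, then $F$ and $F'$ lie in one supporting hyperplane of $S_\la(y)$. They are disjoint. For if $p$ belonged to both, then by smoothness $p-sn$ would be interior to both $S_\la(z)$ and $S_\la(z')$ for small $s>0$, contrary to $g(z,z')\ge\la$. So some affine function on the hyperplane is positive on $F$ and negative on $F'$. It is the $n$-component of the velocity of an infinitesimal rigid motion $\xi$. For any translation $v$ and large $N$, the motion $v+N\xi$ releases $z$ and $-N\xi$ releases $z'$. Hence $\ell(v)\ge0$. \qed

Let $\tau$ be the first time $s\in\{1,2,4,\dots\}$ at which, for every $\la\in[1,2]$, all $z,z'\in H_\la(X_\la(s))$ satisfy $g(z,z')\le\la$. This is a stopping time. The property persists once it holds, because the available sets decrease.

\begin{lemm}\label{isol}
If $S$ is semialgebraic with $C^1$ boundary, then $P[\tau>s]\le Cs^{-\gamma}$ for some $\gamma>0$, and $\E J(\tau)<\infty$.
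\end{lemm}

{\em Proof.} For $\eps\ge0$ and $1\le k\le K$, consider the set of $X\in Q_4^k$ for which there exist $\la\in[1,2]$ and $z,z'\in Q_2$ with
$$
\min\{f_X(z),f_X(z'),g(z,z')\}\ge\la\qquad\mbox{and}\qquad\phi(X)\le\la+\eps .
$$
These sets form a bounded semialgebraic family. By compactness they decrease, as $\eps\downarrow0$, to the set for $\eps=0$, which is null by Lemma \ref{null}. So their measure tends to zero, and by (\ref{clr}) it is $O(\eps^\alpha)$ for some $\alpha>0$.

Use them as $Z_\eps$ in Lemma \ref{window}, with $T$ a power of two. On the event of that lemma, for each $\la$ there is a time $s\le T$ at which any two available placements in $Q_2$ have $g<\la$. So $\tau\le T$ on that event, which proves the tail bound. Finally, by Proposition \ref{pieces},
$$
\E J(\tau)\le\sum_{j\ge0}\|J(2^j)\|_2\,P[\tau=2^j]^{1/2}<\infty .
$$
\qed

\begin{prop}\label{limit}
If $S$ is semialgebraic with $C^1$ boundary, then $t^{1/m}u(t)$ converges to a finite limit.
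\end{prop}

{\em Proof.} Fix $\eta\in(0,1]$ and put $U(t):=\int_1^{1+\eta}Y_\la(t)\,d\la$. By (\ref{pathwise}) with $\kappa=m$, Proposition \ref{pieces} and Lemma \ref{isol},
\begin{equation}\label{late}
\E[U(t);\tau>t/2]\le t^{-1/m-\gamma/2+o(1)}.
\end{equation}

Now condition on the arrivals up to time $\tau$, and suppose $\tau\le t/2$. Divide $[1,1+\eta]$ into at most $J(\tau)$ intervals on which $X:=X_\la(\tau)\cap Q_4$ is constant. Consider one of them, with endpoints $\la'<\la''$, and put
$$
V(\la):=|H_\la(X)|,\qquad V_0(\la):=|H_\la(X)\cap D|,\qquad\la^*:=\max_Df_X .
$$
If $\la\ge\la^*$, then $Y_\la(t)=0$. If $\la<\la^*$, then $H_\la(X)$ meets $D$. By the definition of $\tau$ it then lies in $Q_{7/6}$, and every solid of size $\la$ that meets one of its solids has its placement in $Q_{11/6}\subset Q_2$. Thus $H_\la(X)$ remains available until it first receives an arrival. That arrival is accepted, and afterwards nothing in $Q_2$ is available. So the interval contributes
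\begin{equation}\label{contrib}
\int_{(\la',\la'')}{\bf1}\{\la<\la^*\}\,\frac{V_0(\la)}{V(\la)}\,e^{-(t-\tau)V(\la)}\,d\la
\end{equation}
to the conditional mean of $U(t)$.

The Lipschitz property gives $V(\la^*-\eps)\ge c\eps^m$. Hence $t^{1/m}$ times (\ref{contrib}) is bounded by a non-random constant. It tends to zero unless $\la'<\la^*\le\la''$. In that case (\ref{clr}) shows that, as $\eps\downarrow0$,
$$
\eps^{-m}V(\la^*-\eps)\to v\in(0,\infty],\qquad
\frac{V_0(\la^*-\eps)}{V(\la^*-\eps)}\to w\in[0,1].
$$
Substituting $\la=\la^*-yt^{-1/m}$, we find that $t^{1/m}$ times (\ref{contrib}) tends to $w\int_0^\infty e^{-vy^m}dy$.

Since $\E J(\tau)<\infty$, dominated convergence and (\ref{late}) show that $t^{1/m}\E U(t)$ has a finite limit $A_\eta$. By (\ref{scale}) and the monotonicity of $u$,
$$
(1+\eta)^{-d}\,u((1+\eta)^dt)\le\eta^{-1}\E U(t)\le u(t).
$$
Therefore
$$
(1+\eta)^{-d-d/m}\limsup_{t\to\infty}t^{1/m}u(t)\le A_\eta/\eta\le\liminf_{t\to\infty}t^{1/m}u(t).
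$$
The upper limit is thus finite. Letting $\eta\downarrow0$ shows that it equals the lower limit. \qed

\section{Traps, lower bounds}

In this section we give a geometric criterion for a lower bound and check it in the examples. The proofs of the three theorems are assembled at the end. For compact $O\subset M$ write $g(z,O):=\min_{z'\in O}g(z,z')$.

\begin{defn}
A {\em trap of order $\kappa$} consists of a finite set $X^0\subset M$ and a compact set $O\subset M$, with $\la_0:=\max_Of_{X^0}\in(1/2,2)$, such that:
\begin{enumerate}
\item[{\rm (T1)}] $X^0$ is a $\la_0$-packing;
\item[{\rm (T2)}] every $z$ with $g(z,O)\le\la_0$ and $f_{X^0}(z)\ge\la_0$ is interior to $O$;
\item[{\rm (T3)}] there is $C$ such that for all $X$ near $X^0$ and all $\eps>0$,
$$
|\{z\in O:f_X(z)>\max_Of_X-\eps\}|\le C\eps^\kappa .
$$
\end{enumerate}
\end{defn}

By compactness, (T1) and (T2) persist under small changes of $X^0$ and $\la_0$.

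\begin{prop}\label{lower}
If $S$ has a trap of order $\kappa$, then $u(t)\ge ct^{-1/\kappa}$ for large $t$.
\end{prop}

{\em Proof.} Choose a small $\eta>0$ and a bounded neighbourhood $\cal U$ of $X^0$ with the following properties. For $X\in\cal U$ and $|\la-\la_0|\le\eta$, conditions (T1) and (T2) hold for $(X,\la)$, the bound (T3) holds, and $\la^*(X):=\max_Of_X$ is within $\eta/2$ of $\la_0$. Let $Q_{r-1}$ contain $O$ and all members of $\cal U$.

With positive probability the arrivals in $Q_r\times[0,1]$ form a set $X\in\cal U$. They are then all accepted, at each size under consideration. Let $t$ be large and $\la^*(X)-t^{-1/\kappa}<\la<\la^*(X)$. The part of $O$ available at time $1$ is $H:=\{z\in O:f_X(z)>\la\}$. It is non-empty, it is open by (T2), and $|H|\le C/t$ by (T3).

By (T2), a later acceptance that meets a solid of $H$ must itself lie in $H$. So the first arrival in $H$ is accepted. With conditional probability at least $e^{-C}$ it comes after time $t$. Integrating over $\la$ and using stationarity, we obtain
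$$
(2r)^d\int_{1/2}^2\E Y_\la(t)\,d\la\ge ct^{-1/\kappa}.
$$
By (\ref{scale}) the integrand is at most $2^du(2^{-d}t)$. \qed

\begin{lemm}\label{simplex}
Let $o\in M$ and let $X^0\subset M$ be finite. Suppose that:
\begin{enumerate}
\item[{\rm (a)}] $o$ is the only placement $z$ with $g(z,o)\le1$ and $f_{X^0}(z)\ge1$;
\item[{\rm (b)}] near $(o,X^0)$ there are $C^1$ functions $\psi_i(z,X)\ge f_X(z)$, $0\le i\le m$, whose gradients in $z$ at $(o,X^0)$ are the vertices of a simplex with $0$ in its interior;
\item[{\rm (c)}] arbitrarily near $X^0$ there are $1$-packings $X^1$ such that $\psi_i(o,X^1)=1$ for all $i$, and $f_X(z)=\min_i\psi_i(z,X)$ for $(z,X)$ near $(o,X^1)$.
\end{enumerate}
Then $S$ has a trap of order $m$.
\end{lemm}

{\em Proof.} Let $O$ be a small closed coordinate ball about $o$. By compactness, (a) remains true with $g(z,o)\le1+\eta$ for some $\eta>0$. So (T2) holds for $X^0$ and $O$ with $\la_0=1$. By (b) and the mean value theorem we may also assume that for all $X$ near $X^0$,
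\begin{equation}\label{sharp}
\min_i\,[\psi_i(z,X)-\psi_i(z',X)]\le-c|z-z'|,\qquad z,z'\in O .
\end{equation}
Take $X^1$ as in (c), so near $X^0$ that (T2) and (\ref{sharp}) hold in a neighbourhood of it. The gradients are affinely independent. So for $X$ near $X^1$, the implicit function theorem gives a point $z(X)$ near $o$ at which all the $\psi_i$ agree, with $z(X^1)=o$. By (b), (c) and (\ref{sharp}),
$$
f_X(z)\le f_X(z(X))-c|z-z(X)|,\qquad z\in O .
$$
This gives $\max_Of_{X^1}=1$ and (T3) with $\kappa=m$. Thus $(X^1,O)$ is a trap. \qed

\begin{lemm}\label{examples}
Each solid in Theorem \ref{T2} has a trap of order $m$.
\end{lemm}

{\em Proof.} We check the hypotheses of Lemma \ref{simplex}, with $o$ the placement $S$ itself.

First let $S=\Lambda B$, where $B$ is the unit ball and $\Lambda={\rm diag}(\alpha_1,\dots,\alpha_d)$. Apply $\Lambda^{-1}$ to all solids, which leaves $g$ unchanged. Translates of $S$ become unit balls. A general placement becomes an ellipsoid $x+AB$ of the same volume, with $A=\Lambda^{-1}R\Lambda$. For a unit vector $v$, the contact function of $x+AB$ and the ball $2v+B$ is
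\begin{equation}\label{expand}
\max_{|n|=1}\frac{(2v-x)\cdot n}{1+|A^{\top}n|}
=1-\tfrac12\big(v\cdot x+v\cdot(A-I)v\big)+O(|x|^2+\|A-I\|^2).
\end{equation}
The maximum is non-degenerate, so the contact function is smooth in both solids near this position. For antisymmetric $\Omega$,
$$
v\cdot\Lambda^{-1}\Omega\Lambda v=\sum_{i<j}\Omega_{ij}\Big(\frac{\alpha_j}{\alpha_i}-\frac{\alpha_i}{\alpha_j}\Big)v_iv_j .
$$
So in suitable coordinates on $M$, the gradient of (\ref{expand}) at $o$ is
$$
w(v):=\big(v,\ (v_iv_j)_{i<j,\ \alpha_i\ne\alpha_j}\big)\in\R^m .
$$

{\em Ellipses.} Let $X^0$ consist of the six discs $2v+B$, where $v$ makes the angle $\pm30^\circ$, $\pm90^\circ$ or $\pm150^\circ$ with the first axis. For the $\psi_i$ take the contact functions with the four discs at $\pm30^\circ$ and $\pm150^\circ$. Their gradients are $(v_1,v_2,v_1v_2)$ with $v=(\pm\sqrt3/2,\pm1/2)$. These span $\R^3$ and sum to zero, which gives (b). For (c), move the four discs to the angles $\pm(30^\circ+\delta)$ and $\pm(150^\circ-\delta)$, and push the other two outwards by $C\delta$.

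To prove (a), let $E$ be an ellipse of area $\pi$ which meets $B$ and whose interior avoids the six discs. These discs cover the boundary of the hexagon spanned by their centres. So $E$ lies in the hexagon, and hence in $2B$. Write $E=x+AB$ with $A$ symmetric and with eigenvalues $a\ge1$ and $1/a$. Then $a\le2$ and $|x|\le2-1/a\le3/2$. Put
$$
s:=\frac{a-1}{a+1}\in[0,\tfrac13],\qquad q(y):=|(A+I)^{-1}y|^2,\qquad\zeta:=(A+I)^{-2}x .
$$
The form $4q$ has eigenvalues $(1-s)^2$ and $(1+s)^2$, the first belonging to the major axis of $E$. We have $E+B\supset x+(A+I)B$, and the points $\pm2v$ are not interior to $E+B$. Thus $q(\pm2v-x)\ge1$, that is,
\begin{equation}\label{hex}
4q(v)+q(x)\ge1+4|v\cdot\zeta| .
\end{equation}
Over the six directions, $4q(v)$ has average $1+s^2$, and $|v\cdot\zeta|$ has average at least $|\zeta|/\sqrt3$. Also $q(x)=x\cdot\zeta\le\frac32|\zeta|$. Averaging (\ref{hex}) therefore gives $s^2+q(x)\ge\frac{8}{3\sqrt3}\,q(x)$, whence
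$$
q(x)\le1.9\,s^2 .
$$
On the other hand, some $v$ is within $30^\circ$ of the major axis. For this $v$,
$$
4q(v)\le\tfrac34(1-s)^2+\tfrac14(1+s)^2=1-s+s^2 ,
$$
so (\ref{hex}) gives $q(x)\ge s-s^2\ge2s^2$. Hence $s=0$ and $x=0$, so $E=B$.

{\em Ellipsoids in $\R^3$.} The twelve unit vectors $v$ pointing to the vertices of a regular icosahedron have the following properties.
\begin{enumerate}
\item Their mutual angles exceed $60^\circ$.
\item We have $\max_vv\cdot x>|x|/2$ for all $x\ne0$.
\item The linear forms $(x,N)\mapsto v\cdot x+v\cdot Nv$, where $N$ is symmetric and traceless, have $0$ in the interior of their convex hull.
\end{enumerate}
Indeed, the vectors come in opposite pairs, and $vv^\top$ has average $I/3$. This gives property 2 and shows that the forms sum to zero. The vertices are proportional to the cyclic permutations of $(0,\pm1,\pm\frac{1+\sqrt5}2)$, and substitution shows that the forms have no common zero except $(0,0)$. This gives property 3.

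All three properties survive small perturbations. The coordinates of $w$ are linearly independent analytic functions on the sphere. So we may perturb the twelve vectors in such a way that any $m$ of the vectors $w(v)$ are linearly independent, for each pattern of equal axes. Let $X^0$ consist of the twelve balls $2v+B$, which are disjoint by property 1.

By property 2, the only unit ball that meets $B$ and whose interior avoids $X^0$ is $B$ itself. By property 3 and (\ref{expand}), no other ellipsoid $x+e^NB$ near $B$ has interior avoiding $X^0$. When the axis ratios of $S$ are close to $1$, every transformed placement is close to a unit ball. So (a) follows by compactness.

Property 3 and Carath\'eodory's theorem give $m+1$ of the vectors $w(v)$ whose convex hull contains $0$. Since any $m$ of them are independent, they form a simplex with $0$ in its interior. This is (b). For (c), push the remaining balls slightly outwards.

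{\em Rectangles.} Start with the eight neighbours of $S$ in the rectangular tiling. Slide each of the four side neighbours a small distance $\delta$ clockwise along the common side. Move each corner neighbour outwards by $2\delta$ in both coordinates. The result is a $1$-packing $X^0$.

For $\delta=0$, condition (a) is clear. So for small $\delta$, any placement as in (a) is close to $o$. Its vertical and horizontal chords through the origin must fit between opposite neighbours, which forces it to equal $o$.

Each side neighbour touches $S$ along a segment. At each end of this segment, a vertex of one rectangle lies in the interior of a side of the other. Locally, the contact function is the minimum of two smooth functions, namely the sizes at which these two vertices reach those sides. The gradient of each is a negative multiple of $(n,\det(p,n))$, where $n$ is the outer normal of $S$ and $p$ is the end in question. The determinant has opposite signs at the two ends.

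Choose the ends with positive determinant on the two horizontal sides, and those with negative determinant on the two vertical sides. The four gradients span $\R^3$ and satisfy a linear relation with positive coefficients, which gives (b). For (c), rotate each side neighbour slightly about its chosen end, so that the other end lifts off. \qed

We turn to the solids of Theorem \ref{T3}. Each is a disc flattened along an arc so short that only one neighbour can reach it.

\begin{lemm}\label{dent}
For every $p\in[2,\infty)$ there is a planar solid other than a disc, with $C^2$ boundary of positive curvature, which satisfies $V(2+1/p)$ and has a trap of order $2+1/p$.
\end{lemm}

{\em Proof.} We represent angles in $[-\pi,\pi]$, and put $n(\theta):=(\cos\theta,\sin\theta)$ and $\theta_0:=1/100$. Choose a $C^2$ function $b\ge0$ that vanishes for $|\theta|\ge\theta_0$, equals $1-|\theta|^p$ near $0$, and is less than $1$ for $\theta\ne0$. For small $\delta>0$ the function $h:=1-\delta b$ satisfies $h+h''>0$. It is therefore the support function of a solid $S$ with the stated regularity.

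We have $(1-\delta)B\subset S\subset B$, and we take the origin as centre. Every point of $B\setminus S$ is within distance $\theta_0+\sqrt{2\delta}\le1/40$ of $n(0)$.

{\em The volume condition.} After a rescaling and a rigid motion, we may suppose that $S$ is at distance at least $\eps$ from every solid of a $1$-packing $X$, where $0<\eps\le2$.

At most one of these solids comes within distance $1/20$ of $n(0)$. Otherwise the centres of two of them and of $S$ would lie in a disc of radius $21/20$. Two of the three centres would then be at distance at most $21\sqrt3/20<2(1-\delta)$, which is impossible.

The other solids are at distance at least $\min(\eps,1/40)$ from $B$, and hence from every rotation of $S$. The exceptional solid, if there is one, lies in a half-plane $\{x:x\cdot n(\theta)\ge h(\theta)+\eps\}$. Rotate $S$ through any angle $\omega$ with $|\omega-\theta|\le c\eps^{1/p}$. Its support function in the direction $\theta$ becomes
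$$
h(\theta-\omega)\le\min h+\eps/2\le h(\theta)+\eps/2 .
$$
Each of these rotations, followed by any translation of length at most $c\eps$, avoids all of $X$. These placements have measure at least $c\eps^{2+1/p}$.

{\em The trap.} Let $X^0$ consist of six solids whose centres lie in the directions $0^\circ,60^\circ,\dots,300^\circ$, at distances alternately $2$ and $2.1$ from the origin. Turn their flattened arcs outwards. Let $O$ consist of all placements $(x,\omega)$ with $|x|\le1/100$.

For $\delta=0$ we have $\la_0=1$, and (T1) holds. So does (T2), because a unit disc with centre $x$ overlaps one of the three inner discs if $0<|x|<2$, and overlaps one of the six if $2\le|x|\le2.01$. By continuity, (T1) and (T2) hold for small $\delta$.

It remains to prove (T3). For $X$ near $X^0$, only the three inner solids affect $f_X$ on $O$. Let $r_i(x)$ and $\theta_i(x)$, $i=1,2,3$, be the distances and directions of their centres from $x$. Since they present their circular parts, the contact function of the $i$th with $(x,\omega)$ is
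$$
r_i(x)\,G(\theta_i(x)-\omega),\qquad\mbox{where}\quad
G(\sigma):=\max_\theta\frac{\cos(\theta-\sigma)}{1+h(\theta)} .
$$
For $|\sigma|\ge\theta_0$ we have $G(\sigma)=1/2$, since $2n(\sigma)$ then lies on the boundary of $S+B$. Also $G(0)=1/(2-\delta)$. One of $|\theta|$ and $|\theta-\sigma|$ is at least $|\sigma|/2$, and $p\ge2$, so
\begin{equation}\label{G}
G(\sigma)\le G(0)-c|\sigma|^p .
\end{equation}

Let $F_j(x)$ be the minimum of $G(0)r_j(x)$ and the two numbers $r_i(x)/2$, $i\ne j$. Then $F_j(x)=f_X(x,\theta_j(x))\le\max_Of_X$. The gradients of these three functions are close to three vectors of length $1/2$ at mutual angles $120^\circ$. As in Lemma \ref{simplex}, the functions agree at a point $x_j$ near the origin, and
$$
F_j(x)\le F_j(x_j)-c|x-x_j|\qquad\mbox{for }|x|\le1/100 .
$$

Suppose that $(x,\omega)\in O$ and $f_X(x,\omega)>\max_Of_X-\eps$. Choose $j$ so that $|\theta_i(x)-\omega|\ge\theta_0$ for both $i\ne j$. Then $f_X(x,\omega)\le F_j(x)$, so $|x-x_j|\le C\eps$. Consequently
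$$
G(0)\,r_j(x)\le F_j(x_j)+C\eps,\qquad
G(\theta_j(x)-\omega)\,r_j(x)>F_j(x_j)-\eps .
$$
Now (\ref{G}) gives $|\theta_j(x)-\omega|\le C\eps^{1/p}$. Summing over $j$ proves (T3) with $\kappa=2+1/p$. \qed

{\em Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}.} Every solid satisfies $V(m)$, so Theorem \ref{T1} follows from Propositions \ref{upper} and \ref{limit}. Lemma \ref{examples} and Proposition \ref{lower} give $u(t)\ge ct^{-1/m}$ for the solids of Theorem \ref{T2}. Ellipses and ellipsoids are smooth and semialgebraic, so that theorem now follows from Theorem \ref{T1}. For Theorem \ref{T3}, choose $p\ge2$ with $2+1/p=1/\nu$, and apply Propositions \ref{upper} and \ref{lower} to the solid of Lemma \ref{dent}. \qed

\begin{thebibliography}{99}

\bibitem{Ba} A. Baule, Shape universality classes in the random sequential adsorption of nonspherical particles. {\em Phys. Rev. Lett.} {\bf 119} (2017), 028003.

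\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques. {\em Illinois J. Math.} {\bf 44} (2000), 884--888.

\bibitem{Ev} J. W. Evans, Random and cooperative sequential adsorption. {\em Rev. Mod. Phys.} {\bf 65} (1993), 1281--1329.

\bibitem{Fe} J. Feder, Random sequential adsorption. {\em J. Theor. Biol.} {\bf 87} (1980), 237--254.

\bibitem{HFJ} E. L. Hinrichsen, J. Feder and T. J{\o}ssang, Geometry of random sequential adsorption. {\em J. Stat. Phys.} {\bf 44} (1986), 793--827.

\bibitem{LP} G. Last and M. Penrose, {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MSS} B. Mishra, J. T. Schwartz and M. Sharir, On the existence and synthesis of multifinger positive grips. {\em Algorithmica} {\bf 2} (1987), 541--558.

\bibitem{Pe} M. D. Penrose, Random parking, sequential adsorption, and the jamming limit. {\em Comm. Math. Phys.} {\bf 218} (2001), 153--176.

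\bibitem{PY} M. D. Penrose and J. E. Yukich, Limit theory for random sequential packing and deposition. {\em Ann. Appl. Probab.} {\bf 12} (2002), 272--301.

\bibitem{PW} J. W. Perram and M. S. Wertheim, Statistical mechanics of hard ellipsoids. I. Overlap algorithm and the contact function. {\em J. Comput. Phys.} {\bf 58} (1985), 409--416.

\bibitem{Po} Y. Pomeau, Some asymptotic estimates in the random parking problem. {\em J. Phys. A} {\bf 13} (1980), L193--L196.

\bibitem{Re} A. R\'enyi, On a one-dimensional problem concerning random space filling. {\em Publ. Math. Inst. Hung. Acad. Sci.} {\bf 3} (1958), 109--127.

\bibitem{SPY} T. Schreiber, M. D. Penrose and J. E. Yukich, Gaussian limits for multidimensional random sequential packing at saturation. {\em Comm. Math. Phys.} {\bf 272} (2007), 167--183.

\bibitem{Sw} R. H. Swendsen, Dynamics of random sequential adsorption. {\em Phys. Rev. A} {\bf 24} (1981), 504--508.

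\bibitem{TTS} J. Talbot, G. Tarjus and P. Schaaf, Unexpected asymptotic behavior in random sequential adsorption of nonspherical particles. {\em Phys. Rev. A} {\bf 40} (1989), 4808--4811.

\bibitem{TTVV} J. Talbot, G. Tarjus, P. R. Van Tassel and P. Viot, From car parking to protein adsorption: an overview of sequential adsorption processes. {\em Colloids Surf. A} {\bf 165} (2000), 287--324.

\bibitem{VT} P. Viot and G. Tarjus, Random sequential addition of unoriented squares: breakdown of Swendsen's conjecture. {\em Europhys. Lett.} {\bf 13} (1990), 295--300.

\bibitem{VTRT} P. Viot, G. Tarjus, S. M. Ricci and J. Talbot, Random sequential adsorption of anisotropic particles. I. Jamming limit and asymptotic behavior. {\em J. Chem. Phys.} {\bf 97} (1992), 5212--5218.

\end{thebibliography}

\end{document}
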